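# Multiplicity, colength and the number of generators of an ideal

Claude

*Autonomous unpublished manuscript*

## Introduction

How small the colength of an ideal can be, compared with its multiplicity, is an old question in local algebra. Let $(R,\mathfrak m)$ be a Noetherian local ring of dimension $d$, and let $I$ be an $\mathfrak m$-primary ideal. In 1960 Lech [Le] proved that
$$e(I)\le d!\;e(R)\,\ell(R/I).$$
In characteristic $p$ this is refined by the inequality $e_{HK}(I)\ge e(I)/d!$ for the Hilbert–Kunz multiplicity. The factor $d!$ is approached by high powers of an ideal, which need many generators, whereas for a parameter ideal it can be omitted. We address the following problem.

**Problem.** Given $\mu\ge d\ge2$, what are the best constants in these inequalities for ideals generated by $\mu$ elements?

Partial answers are known. Buchweitz and Chen [BC] gave a lower bound for the maximal ideal of a homogeneous hypersurface, where $\mu=d+1$, and showed that it is attained for $d\le3$. For arbitrary ideals, Hanes [Ha] proved that
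$$e_{HK}(I)\ge\frac{\mu}{(\mu^{1/(d-1)}-1)^{d-1}}\cdot\frac{e(I)}{d!}.$$
Related estimates were obtained by Watanabe and Yoshida [WY]. We know of no earlier determination of the best constant for general $d$ and $\mu$.

To state our answer, set
$$\chi_{d,j}(s):=\frac1{(d-1)!}\sum_{i=0}^j(-1)^i\binom ji(s-i)_+^{d-1}.$$
Let $z$ be the least positive zero of $\chi_{d,\mu}$, and let
$$\beta(d,\mu):=\int_0^z\chi_{d,\mu}(s)\,ds=\frac1{d!}\sum_{i=0}^\mu(-1)^i\binom\mu i(z-i)_+^d .$$

**Theorem (4.2).** *Let $R$ be a Noetherian local ring of characteristic $p$ and dimension $d\ge2$, and let $I$ be an $\mathfrak m$-primary ideal generated by $\mu$ elements. Then*
$$e_{HK}(I)\ge\beta(d,\mu)\,e(I).$$
*The constant is optimal for all $p$, $d$ and $\mu$. It remains optimal if $R$ is required to be regular, or if $I$ is required to be the maximal ideal.*

**Theorem (4.3).** *Let $R$ be a Noetherian local ring of dimension $d\ge2$ which has characteristic $p$, or is regular and contains a field. If $I$ is $\mathfrak m$-primary and generated by $\mu$ elements, then*
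$$e(I)\le\beta(d,\mu)^{-1}\,e(R)\,\ell(R/I).$$
*The constant is optimal in every characteristic.*

We have $\beta(d,d)=1$, and $\beta(d,d+1)$ is the constant of Buchweitz and Chen. If $\mu\ge2^{d-1}$, then $z\le2$ and we recover Hanes's constant, which is therefore optimal in that range. Between these cases the gain can be large. For instance, $\beta(d,d+2)$ has order $1/d$, while Hanes's constant for $\mu=d+2$ decays faster than exponentially.

Both the inequality and its optimality depend on the Hilbert function of $j$ general forms of degree $N$ in $d$ variables. Fröberg [Fr] conjectured a formula for this function. It is known for $d\le3$ [Fr, An], for $j=d+1$ in characteristic zero [St], and in various further ranges, such as those in [Ne]. We do not prove the exact formula. We need its leading term as $N\to\infty$, in every characteristic, and our induction determines this term for all Koszul homology modules at once.

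The idea is to filter the Koszul complex by the last variable, as in the study of generic initial ideals (see [Pa]). Each homology space then degenerates to a sum of consecutive graded pieces of a module in one variable fewer. Multiplication by a form degenerates to a block Toeplitz matrix between two such sums. We cut this matrix into small blocks along the monotone map that matches their dimensions, and treat the blocks by induction.

In **section 1** we collect some facts on multiplicities, on the functions $\chi_{d,j}$ and on filtered complexes. In **section 2** we study the matrices just mentioned. In **section 3** we determine the asymptotic Koszul homology of general forms. In **section 4** we pass to local rings and prove the two theorems above. The passage combines Fröberg's inequality for adding one form [Fr] with a specialisation to a Noether normalisation, a device used by Brenner and Fischbacher-Weitz [BF] for tight closure.

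## Notation and conventions

We write $s_+^n=s^n$ for $s>0$, and $s_+^n=0$ otherwise.

In sections 2 and 3 we work over an algebraically closed field $\Omega$ of arbitrary characteristic and infinite transcendence degree over its prime field. The integer $N$ runs through any sequence tending to infinity. A *degree* is an integer $t$, depending on $N$, for which
$$\hat t:=\lim t/N$$
exists and is finite.

When the spaces under discussion have dimension $O(N^n)$, *negligible* means of dimension $o(N^n)$. A linear map has *almost maximal rank* if its rank differs from the smaller of the two dimensions by $o(N^n)$. For graded pieces of modules in $d$ variables we take $n=d-1$. The *general rank* of a linear family of maps is the largest rank of a member.

## 1. Preliminaries

This section provides the tools used later on.

### 1.1. Multiplicities

In characteristic $p$, with $q$ running over the powers of $p$,
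$$e_{HK}(I):=\lim \ell(R/I^{[q]})/q^d$$
exists by [Mo]. We use the following standard facts (see [Hu] and [HS]).

- Both $e$ and $e_{HK}$ are unchanged by completion and by passing to $R[T]_{\mathfrak mR[T]}$.
- Both satisfy the associativity formula over the minimal primes of maximal dimension.
- Both are multiplied by the rank under a finite extension of local domains with the same residue field.
- We have $e_{HK}(I)\le e(R)\,\ell(R/I)$, with equality if $R$ is regular.

### 1.2. The expected densities

From the definition we get
$$\chi_{d,j+1}(s)=\chi_{d,j}(s)-\chi_{d,j}(s-1),\qquad \chi_{d+1,j}(s)=\int_0^s\chi_{d,j}.$$
Moreover, $\chi_{d,d}$ is the $d$-fold convolution of the indicator function of $(0,1]$.

**Lemma 1.1.** *Let $d\ge1$, $j\ge0$ and $\chi=\chi_{d,j}$. If $j<d$, then $\chi>0$ on $L_0:=(0,\infty)$. If $j\ge d$, then $\chi$ vanishes outside $[0,j]$, and there are numbers*
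$$0=z_0<z_1<\dots<z_{j-d+1}=j$$
*such that $(-1)^i\chi>0$ on $L_i:=(z_i,z_{i+1})$.*

*In both cases $|\chi|$ is log-concave on each $L_i$. If $d\ge2$, each $L_i$ has length greater than one.*

*Proof.* If $d=1$, then $\chi=1$ on $(0,\infty)$ for $j=0$, and $\chi=(-1)^i\binom{j-1}i$ on $(i,i+1)$ for $j\ge1$. We proceed by induction on $d$. Recall that the integral of a log-concave function is log-concave as a function of either endpoint. This settles the case $j<d$.

Let $j\ge d\ge2$. For every $s$, the sequence $(\chi(s+n))_{n\in\mathbb Z}$ is the $(j-d)$th difference of a non-zero, non-negative, finitely supported sequence. It therefore changes sign at least $j-d$ times.

By induction, $[0,j]$ is divided into $j-d+2$ intervals on which $\chi$ is alternately strictly increasing and strictly decreasing. Since $\chi(0)=\chi(j)=0$, there must be exactly one zero inside each of the $j-d$ middle intervals, and no other zero in $(0,j)$. This gives the $z_i$. It also shows that each $L_i$ meets $s+\mathbb Z$ for every $s$, so its length exceeds one.

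Finally, $|\chi|$ first increases and then decreases on $L_i$. On each of the two parts it is an integral of the log-concave function $|\chi_{d-1,j}|$. Hence it is log-concave on $L_i$. ∎

We call the $L_i$ the *lobes* of $\chi_{d,j}$, and put $L_i=\emptyset$ for all other integers $i$. Let $h_i$ equal $|\chi_{d,j}|$ on $L_i$ and zero elsewhere, and let
$$\phi_i:=h_i-h_{i-1}.$$
The analogues of $L_i,h_i$ for $(d-1,j)$ are denoted by $\Lambda_i,g_i$. Those for $(d,j+1)$ are denoted by $\tilde L_i,\tilde h_i$.

**Lemma 1.2.** *Let $d\ge2$.*

1. *The function $\phi_i$ is continuous, has derivative $g_i$ on $\Lambda_i$, and is non-increasing on each component of $\mathbb R\setminus\Lambda_i$. If $\Lambda_i\neq\emptyset$, it takes each of its values exactly once on $\overline{\Lambda_i}$.*
2. *For $1\le i\le j-d$, the quotient $h_i(s)/h_{i-1}(s-1)$ is non-decreasing on $(z_i,z_i+1)$.*
3. *We have*
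$$\tilde h_i(s)=\big(\phi_i(s)-\phi_i(s-1)\big)_+=\big(h_i(s)-h_i(s-1)\big)_++\big(h_{i-1}(s-1)-h_{i-1}(s)\big)_+ .$$

*Proof.* Part 1 restates the interlacing found in the previous proof.

For part 2, each of these $j-d$ quotients runs from $0$ to $\infty$, and their intervals are disjoint. If one were not non-decreasing, then for some $\theta>0$ the compactly supported function
$$\chi_{d,j}(s)+\theta\chi_{d,j}(s-1)$$
would change sign at least $j-d+2$ times. Each differentiation adds a sign change. Its $(d-1)$th derivative would thus change sign at least $j+1$ times, which is impossible for a step function with $j+1$ steps.

For part 3, the last two expressions agree because $L_{i-1}$ lies to the left of $L_i$. Call their value $w_i(s)$. The case $j<d$ is clear, since $h_0$ is then non-decreasing. Let $j\ge d$. As the lobes have length greater than one, at most one $w_i$ is non-zero at any point. Furthermore, $\sum(-1)^iw_i=\chi_{d,j+1}$, and $w_i(z_i+\frac12)>0$ for $0\le i\le j-d+1$. Since $\chi_{d,j+1}$ has exactly $j-d+2$ lobes, the open set $\{w_i>0\}$ is $\tilde L_i$. ∎

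**Lemma 1.3.** *Let $g$ be positive and log-concave on an open interval containing the bounded, non-empty intervals $A=(a,b)$ and $A'=(a',b')$. Suppose that $0\le a'-a\le\Delta$ and $0\le b'-b\le\Delta$. Let $\tau:A\to A'$ be the increasing bijection such that*
$$\tau'(s)\,g(\tau(s))=c\,g(s),\qquad c=\textstyle\int_{A'}g\big/\int_Ag .$$
*Then $0\le\tau(s)-s\le\Delta$. The first inequality is strict unless $A=A'$.*

*Proof.* Consider the probability densities proportional to
$$g(s)1_A(s),\qquad g(s)1_{A'}(s),\qquad g(s-\Delta)1_A(s-\Delta).$$
The quotient of each by the preceding one is non-decreasing on the union of their supports. For the last quotient this follows from log-concavity. Their quantiles are therefore ordered, which gives both inequalities.

If $\tau(s)=s$, then $\int_a^sg\big/\int_s^bg=\int_{a'}^sg\big/\int_s^{b'}g$. This forces $A=A'$. ∎

### 1.3. Filtered complexes

Let $C$ be a complex with an increasing filtration by finite-dimensional subcomplexes $C_{\le t}$, which vanish for $t<0$. Write
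$$C(u,v):=C_{\le v}/C_{\le u}.$$

We use the normal form of a filtered complex over a field [Ba]. Each $C_{\le T}$ has a basis, compatible with the filtration and the homological grading, which consists of unpaired cycles and of disjoint pairs $\{b,\partial b\}$. We call the members of a pair *partners*, and the filtration degree of a basis vector its *level*.

It follows that, for $u\le v\le T$, a basis of $H_i(C(u,v))$ is given by the vectors of homological degree $i$ which have level in $(u,v]$ and have no partner with level in $(u,v]$.

## 2. Band operators

In this section we introduce the class of matrices on which the induction runs. We show how to cut them into blocks, and treat the case of scalar entries.

For $r\ge0$ and $p\in\mathbb Z_{>0}^r$, let $V_p$ have basis $e_a$, with $0\le a_l<p_l$ for all $l$. Given also $q\in\mathbb Z_{>0}^r$, call $\kappa\in\mathbb Z^r$ *allowed* if each $\kappa_l$ lies between $0$ and $q_l-p_l$, endpoints included. Define $T_\kappa:V_p\to V_q$ by $e_a\mapsto e_{a+\kappa}$, where a vector with index out of range is zero.

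If $M$ is a graded module and $t\le t'$, a *band operator* from $M_t$ to $M_{t'}$, of *shape* $(p,q)$, is a map
$$\sum_{\kappa\text{ allowed}}T_\kappa\otimes G_\kappa:\;V_p\otimes M_t\longrightarrow V_q\otimes M_{t'},$$
where the $G_\kappa$ are forms of degree $t'-t$. For $r=0$ this is multiplication by one form.

In asymptotic statements $r$ is fixed, and the $p_l$ and $q_l$ are degrees with positive limits. The error terms then carry an extra factor $N^r$.

### 2.1. Cutting into blocks

Consider finite-dimensional spaces $U_\sigma$, $U'_{\sigma'}$ and $\mathcal G_\kappa$, together with linear maps $\mathcal G_{\sigma'-\sigma}\to\operatorname{Hom}(U_\sigma,U'_{\sigma'})$. Each choice of elements $G_\kappa\in\mathcal G_\kappa$ gives a matrix $(G_{\sigma'-\sigma})$.

Fix integers $\sigma_0<\dots<\sigma_m$ and $\sigma'_0<\dots<\sigma'_m$, and put $\kappa_a=\sigma'_a-\sigma_a$. The $a$th *block* is the submatrix with
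$$\sigma_{a-1}\le\sigma<\sigma_a,\qquad \sigma'_{a-1}\le\sigma'<\sigma'_a,$$
in which $G_\kappa$ is replaced by zero unless $\kappa$ lies between $\kappa_{a-1}$ and $\kappa_a$.

**Lemma 2.1.** *Suppose that no $\kappa_b$ lies strictly between $\kappa_{a-1}$ and $\kappa_a$, for any $a$. Then the general rank of the matrix is at least the sum of the general ranks of its blocks.*

*Proof.* Discard the rows and columns outside the blocks. Let $w(x)=\sum_c|x-c|$, where $c$ runs over the distinct values of the $\kappa_a$. Choose integers $\lambda_a$ such that $w(x)-\lambda_ax$ is minimal exactly on the segment joining $\kappa_{a-1}$ and $\kappa_a$.

Let $\alpha$ and $\gamma$ be continuous, with slope $\lambda_a$ on $[\sigma_{a-1},\sigma_a]$ and on $[\sigma'_{a-1},\sigma'_a]$, respectively. Normalise them by $\alpha(\sigma_0)=0$ and $\gamma(\sigma'_0)=w(\kappa_0)$. Set
$$\omega(\xi,\eta):=w(\eta-\xi)+\alpha(\xi)-\gamma(\eta).$$
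Let $\tau$ be the piecewise linear map with $\tau(\sigma_a)=\sigma'_a$. On the $a$th rectangle, $\omega$ differs by a constant from $w(x)-\lambda_ax$, where $x=\eta-\xi$. Hence $\omega$ is constant, and so zero, on the graph of $\tau$.

For $\xi$ in the $a$th interval,
$$\partial_\xi\omega=\lambda_a-w'(\eta-\xi).$$
Since $\lambda_a$ is the slope of a supporting line of $w$ at $\tau(\xi)-\xi$, this is non-negative if $\eta<\tau(\xi)$ and non-positive if $\eta>\tau(\xi)$. Thus $\omega\ge0$.

Rescaling the $G_\kappa$, the rows and the columns, we may multiply the entry $(\sigma',\sigma)$ by $\varepsilon^{2\omega(\sigma+1/2,\;\sigma'+1/2)}$. Setting $\varepsilon=0$ does not increase the general rank. The diagonal blocks of the resulting matrix are exactly those defined above.

Suppose an entry with $\sigma\ge\sigma_a$ and $\sigma'<\sigma'_a$ survives. Then $\omega(\,\cdot\,,\sigma'+\frac12)$ vanishes near $\sigma_a$, so $\lambda_a\le w'(\kappa_a^-)$. In the same way, a surviving entry with $\sigma<\sigma_a$ and $\sigma'\ge\sigma'_a$ gives $\lambda_a\ge w'(\kappa_a^+)$. These cannot both hold.

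Each cut is therefore crossed in at most one direction. So the matrix is block triangular for some ordering of the blocks, and the result follows. ∎

### 2.2. Scalar entries

**Lemma 2.2.** *A general linear combination of the allowed maps $T_\kappa:V_p\to V_q$ has almost maximal rank.*

*Proof.* For the shape $((n,n+1),(n+1,n))$, the map $T_{(0,0)}+T_{(1,-1)}$ is invertible. Indeed, it preserves $a_1+a_2$, and for each value of this sum it is a square unitriangular matrix.

Fix $n$. Suppose that $\hat q_1/\hat p_1$ and $\hat p_2/\hat q_2$ both exceed $1+1/n$. Let $p'$ be obtained from $p$ by setting
$$p'_1=p_1+\lfloor p_1/n\rfloor,\qquad p'_2=p_2-\lfloor p_2/(n+1)\rfloor .$$
Apply lemma 2.1 to the first coordinate, with cuts $an$ and $a(n+1)$, and then to the second, with cuts $a(n+1)$ and $an$. By the previous paragraph, some operator of shape $(p,p')$ has kernel and cokernel of dimension $O(N^{r-1})$.

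Each $p'_l$ lies between $p_l$ and $q_l$. Hence operators of shapes $(p,p')$ and $(p',q)$ compose to one of shape $(p,q)$, and we may replace $p$ by $p'$.

After finitely many steps of this kind, on any pairs of coordinates, either all $\hat q_l/\hat p_l$ or all $\hat p_l/\hat q_l$ are at most $1+1/n$. Now $T_0$ has rank
$$\prod_l\min(p_l,q_l)\ge(1+1/n)^{-r}\min(\dim V_p,\dim V_q)-o(N^r).$$
Since $n$ is arbitrary, the lemma follows. ∎

## 3. Koszul homology of general forms

Let $F_1,F_2,\dots\in\Omega[x_1,\dots,x_d]$ be forms of degree $N$ with algebraically independent coefficients. Let $K$ be the graded Koszul complex of $F_1,\dots,F_j$, and let $H_i$ be its homology. In this section we prove the following three statements together, for every $i$, by induction on $d$ and then on $j$.

**(A)** For every degree $t$, with $\hat t\notin\mathbb Z$ if $d=1$,
$$\dim(H_i)_t=h_i(\hat t)N^{d-1}+o(N^{d-1}).$$

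**(B)** If $t\le t'$ and $\hat t,\hat t'\in L_i$, then $x_d^{t'-t}:(H_i)_t\to(H_i)_{t'}$ has almost maximal rank.

**(C)** For the same $t,t'$, a general band operator of any shape from $(H_i)_t$ to $(H_i)_{t'}$ has almost maximal rank.

### 3.1. First cases

**Lemma 3.1.** *All three statements hold for $d=1$. Statements (A) and (B) hold for $j<d$.*

*Proof.* For $d=1$ and $j\ge1$, the module $H_i$ is a sum of $\binom{j-1}i$ copies of $(\Omega[x_1]/(x_1^N))(-iN)$. For $j=0$ we have $H_0=\Omega[x_1]$. So (A) and (B) are clear, and (C) is lemma 2.2.

For $j<d$, the sequence $F_1,\dots,F_j,x_d$ is regular, which gives (A) and (B). ∎

We shall also use the following remark, which holds for all $j$. Multiplication by $x_d$ on $H_i$ has kernel and cokernel of dimension $O(N^{d-2})$ in each degree $t=O(N)$, because they are subquotients of the homology of $K/x_dK$. For $d=1$ it is bijective inside the lobe.

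Until the end of section 3.4, let $d\ge2$. We assume (A), (B) and (C) in $d-1$ variables, and (A) and (B) for $(d,j)$.

### 3.2. Windows

Let $E_i$ be the homology of $K/x_dK$, which is the Koszul complex of general forms in $d-1$ variables. Let $C$ be the complex obtained from $K$ by setting $x_d=1$, filtered by the images $C_{\le t}\cong K_t$. The inclusions correspond to multiplication by $x_d$, and
$$H_i(C(\sigma-1,\sigma))=(E_i)_\sigma .$$

Filter $H_i(C(u,v))$ by the images of the $H_i(C(u,\sigma))$. Its graded piece $\operatorname{gr}_\sigma$ is naturally a subquotient of $(E_i)_\sigma$.

For real numbers $a\le b$, define the *window*
$$W_i(a,b):=\{s\in\Lambda_i:\ \phi_i(a)<\phi_i(s)<\phi_i(b)\}.$$
For $s\in\Lambda_i$ with $\phi_i(s)\ne0$, let $s^*$ be the other point at which $\phi_i$ takes the same value. If $j<d$ there is none, and we put $s^*=\infty$. By the shape of $\phi_i$,
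$$s\in W_i(a,b)\iff s\in(a,b)\ \text{ and }\ s^*\notin[a,b].\tag{1}$$
In particular, $W_i(a,b)\subseteq[a,b]$.

**Lemma 3.2.** *Let $u\le v$ be degrees and $W=W_i(\hat u,\hat v)$. Then*
$$\sum_{\sigma/N\in W}\big(\dim(E_i)_\sigma-\dim\operatorname{gr}_\sigma\big)+\sum_{\sigma/N\notin W}\dim\operatorname{gr}_\sigma=o(N^{d-1}).$$
*Consequently,*
$$\dim H_i(C(u,v))=\big(\phi_i(\hat v)-\phi_i(\hat u)\big)_+N^{d-1}+o(N^{d-1}).\tag{2}$$

*Proof.* Take a basis as in section 1.3, with $T$ a large multiple of $N$, and discard the pairs whose members have the same level. The remaining vectors of homological degree $i$ and level $\sigma$ form a basis of $(E_i)_\sigma$. We divide all levels by $N$ and all counts by $N^{d-1}$. By (A) in $d-1$ variables and dominated convergence, these vectors have limiting density $g_i$.

If $j<d$, then $E_i=0$ for $i>0$. No pairs remain, and the lemma is clear.

Let $j\ge d$ and $0<c<c'<\max h_i$. Write $\{h_i>c\}=(a,b)$ and $\{h_i>c'\}=(a',b')$. Let $\operatorname{rk}(s,s')$ be the limiting normalised rank of the power of $x_d$ on $H_i$ between degrees $\lfloor sN\rfloor$ and $\lfloor s'N\rfloor$. It counts the basis cycles of homological degree $i$ and level at most $s$ which have no partner of level at most $s'$.

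By (A) and (B), the cycles with level in $(a,a']$ and partner in $(b',b]$ have limiting count
$$\operatorname{rk}(a',b')-\operatorname{rk}(a,b')-\operatorname{rk}(a',b)+\operatorname{rk}(a,b)=c'-c .$$
This equals both $\int_a^{a'}g_i$ and $\int_{b'}^bg_{i+1}$. So these pairs account for all but negligibly many of the vectors with level in those two intervals.

Subdivide the range of each $h_i$ arbitrarily finely. We see that all but negligibly many vectors, of level $s$, have their partner arbitrarily close to $s^*$. The first assertion now follows from (1) and section 1.3. Integrating $g_i$ over $W$ gives (2). ∎

### 3.3. Moving a window

A polynomial of degree at most $D$ in $x_1,\dots,x_{d-1}$ maps $C(u,v)$ to $C(u+D,v+D)$. We can therefore form band operators with such polynomials as entries.

**Proposition 3.3.** *Let $u\le v$ and $D\ge0$ be degrees such that*
$$\phi_i(\hat u)\le\phi_i(\hat u+\hat D),\qquad\phi_i(\hat v)\le\phi_i(\hat v+\hat D).$$
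*Then a general band operator of any shape $(p,q)$ from $H_i(C(u,v))$ to $H_i(C(u+D,v+D))$ has almost maximal rank.*

*Proof.* Let $A$ and $A'$ be the windows of the source and of the target. We may assume that both are non-empty. Write $E=E_i$ and $g=g_i$.

*Step 1: the endpoints.* Let $\rho(a)\in\overline{\Lambda_i}$ be the point with $\phi_i(\rho(a))=\phi_i(a)$. Then $W_i(a,b)=(\rho(a),\rho(b))$, and this interval lies in $[a,b]$. So $\phi_i(a)\le\phi_i(a+\hat D)$ implies
$$0\le\rho(a+\hat D)-\rho(a)\le\hat D.$$
Taking $a=\hat u$ and $a=\hat v$, we see that lemma 1.3 applies to $A$ and $A'$, with $\Delta=\hat D$. Let $\tau$ be the map it provides.

*Step 2: passing to graded pieces.* The homogeneous part of degree $\kappa$ of an entry raises the filtration by at most $\kappa$. Split both filtrations. Multiply that homogeneous part by $\varepsilon^\kappa$, the piece $\sigma$ of the source by $\varepsilon^\sigma$, and the piece $\sigma'$ of the target by $\varepsilon^{-\sigma'}$.

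At $\varepsilon=0$ only the maps $\operatorname{gr}_\sigma\to\operatorname{gr}_{\sigma+\kappa}$ remain, and they are induced by multiplication on $E$. By lemma 3.2, it is enough to prove almost maximal rank for the general matrix
$$(G_{\sigma'-\sigma}):\ \bigoplus_{\sigma/N\in A}V_p\otimes E_\sigma\longrightarrow\bigoplus_{\sigma'/N\in A'}V_q\otimes E_{\sigma'} .\tag{3}$$
Here $G_\kappa$ is a band operator with entries of degree $\kappa$ for $0\le\kappa\le D$, and is zero otherwise.

If $A=A'$, we use $G_0$ alone and apply lemma 2.2. Assume from now on that $A\ne A'$, so that $\tau(s)>s$ on $A$.

*Step 3: cutting.* Fix a compact interval $A_0\subset A$. Interpolate $\tau$ linearly on a partition of $A_0$ of small mesh $\delta$. The displacement $\tau(s)-s$ takes finitely many values at the nodes. On each piece where the interpolated displacement is not constant, add a node wherever it takes one of those values.

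Approximate $N$ times the nodes by degrees $\sigma_a$. Approximate $N$ times their displacements by degrees $\kappa_a\in[0,D]$, using the same integer for equal displacements. Put $\sigma'_a=\sigma_a+\kappa_a$. For large $N$, lemma 2.1 applies to these cuts. If $\delta$ is small, we also have $\sigma_a\le\sigma'_{a-1}$.

*Step 4: the blocks.* Let $m_a=\sigma_a-\sigma_{a-1}$ and $m'_a=\sigma'_a-\sigma'_{a-1}$. By (C) in $d-1$ variables, there is a band operator of almost maximal rank from $E_{\sigma_a}$ to $E_{\sigma'_{a-1}}$, of shape
$$\big((p,m_a),\,(q,m'_a)\big).$$
Index the last coordinate by $\sigma-\sigma_{a-1}$ in the source and by $\sigma'-\sigma'_{a-1}$ in the target. With $y=x_{d-1}$, compose the operator with the maps
$$y^{\sigma_a-\sigma}:E_\sigma\to E_{\sigma_a},\qquad y^{\sigma'-\sigma'_{a-1}}:E_{\sigma'_{a-1}}\to E_{\sigma'} .$$

The entries of the composite depend only on $\sigma'-\sigma$. Since $m'_a-m_a=\kappa_a-\kappa_{a-1}$, they vanish unless $\sigma'-\sigma$ lies between $\kappa_{a-1}$ and $\kappa_a$. The composite is therefore an instance of the $a$th block of (3).

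By the remark after lemma 3.1, the powers of $y$ lower its rank by at most $O\big((m_a^2+m_a'^2)N^{r+d-3}\big)$. Summed over $a$, this is $O(\delta N^{r+d-1})$.

Let $P=\prod\hat p_l$ and $Q=\prod\hat q_l$. Add the ranks of the blocks, divide by $N^{r+d-1}$, and let first $N\to\infty$ and then $\delta\to0$. The lower limit of the normalised general rank of (3) is at least
$$\int_{A_0}\min\big(Pg(s),\,Q\,\tau'(s)g(\tau(s))\big)\,ds=\min(P,Qc)\int_{A_0}g,$$
with $c$ as in lemma 1.3. As $A_0$ exhausts $A$, this tends to $\min(P\int_Ag,\,Q\int_{A'}g)$, as required. ∎

**Corollary 3.4.** *Statement (C) holds for $(d,j)$.*

*Proof.* Let $D=t'-t$. If $h_i(\hat t)\le h_i(\hat t')$, apply proposition 3.3 with $u=-D-N$ and $v=t$. The two spaces are then $(H_i)_t$ and $(H_i)_{t'}$.

Otherwise $j\ge d$ and $\phi_{i+1}(\hat t)<\phi_{i+1}(\hat t')$. Apply the proposition in homological degree $i+1$, with $u=t$ and $v=(j+1)N$. The connecting maps
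$$H_{i+1}(C(t,v))\to(H_i)_t,\qquad H_{i+1}(C(t',v+D))\to(H_i)_{t'}$$
commute with multiplication. Their kernels and cokernels are negligible, because by (A) the homology of $K_v$ and of $K_{v+D}$ is negligible. ∎

### 3.4. Adding a form

**Proposition 3.5.** *Statements (A) and (B) hold for $(d,j+1)$.*

*Proof.* Write $F=F_{j+1}$, and use a tilde for the objects attached to $j+1$ forms. The coefficients of $F$ are algebraically independent of the earlier ones, so $F$ attains the general ranks in proposition 3.3 and corollary 3.4 for $r=0$.

Statement (A) follows from corollary 3.4, lemma 1.2(3) and the exact sequence
$$0\to H_i/FH_i\to\tilde H_i\to(0:_{H_{i-1}}F)(-N)\to0.$$

For (B), let $u\le v$ with $\hat u,\hat v\in\tilde L_i$. The cokernel of $x_d^{v-u}:(\tilde H_i)_u\to(\tilde H_i)_v$ embeds in $H_i(\tilde C(u,v))$. Its kernel is a quotient of $H_{i+1}(\tilde C(u,v))$. It is enough to show that one of these two spaces is negligible.

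The complex $\tilde C(u,v)$ is the cone of
$$F:\ X:=C(u-N,v-N)\longrightarrow Y:=C(u,v).$$
Denoting by $f$ the induced map $H_i(X)\to H_i(Y)$, we get
$$\dim H_i(\tilde C(u,v))\le\dim\operatorname{coker}f+\dim H_{i-1}(X),\tag{4}$$
$$\dim H_{i+1}(\tilde C(u,v))\le\dim\ker f+\dim H_{i+1}(Y).\tag{5}$$

By lemma 1.2(3), we have $\phi_i(s-1)<\phi_i(s)$ for $s=\hat u,\hat v$. Hence $f$ has almost maximal rank, by proposition 3.3.

The same inequality gives $s\in L_i$ or $s-1\in L_{i-1}$. Since the lobes have length greater than one, $s-1\notin L_{i-2}$ and $s\notin L_{i+1}$. By (2), the space $H_{i-1}(X)$ is therefore negligible unless
$$h_{i-1}(\hat u-1)<h_{i-1}(\hat v-1),\tag{6}$$
and $H_{i+1}(Y)$ is negligible unless
$$h_i(\hat u)>h_i(\hat v).\tag{7}$$

If both inequalities held, we would have $z_i<\hat u\le\hat v<z_i+1$, and they would contradict lemma 1.2(2). Three cases remain.

- If neither holds, the right side of (4) or of (5) is negligible, because $f$ has almost maximal rank.
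- If only (6) holds, then $H_i(X)$ is negligible by (2). So is the right side of (5).
- If only (7) holds, then $H_i(Y)$ is negligible by (2). So is the right side of (4). ∎

### 3.5. Main theorem

Lemma 3.1, corollary 3.4 and proposition 3.5 complete the induction. We record the statement needed later.

**Theorem 3.6.** *Let $d\ge2$ and $j\ge0$. In every characteristic, the Koszul homology of $j$ general forms of degree $N$ in $d$ variables satisfies*
$$\dim(H_i)_t=h_i(s)N^{d-1}+o(N^{d-1})\qquad\text{as }N\to\infty,\ t/N\to s .$$

In particular, put
$$\psi_j(s):=\int_0^sh_0,$$
where $h_0$ is taken for the pair $(d,j)$. Let $k$ be any infinite field. Specialising the coefficients so as to preserve finitely many ranks for each $N$, and using dominated convergence, we obtain forms over $k$ such that
$$\dim_k k[x_1,\dots,x_d]\big/\big((F_1,\dots,F_j)+(x_1,\dots,x_d)^t\big)=\psi_j(\hat t)N^d+o(N^d)\tag{8}$$
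for all $j\le\mu$ and all degrees $t\le\mu N$. Note that $\psi_\mu(\mu)=\beta(d,\mu)$ for $\mu\ge d$.

## 4. Ideals in local rings

We now transfer (8) to an arbitrary local ring and solve the problem stated in the introduction.

### 4.1. Elements of high order

**Proposition 4.1.** *Let $R$ be a complete local domain of dimension $d\ge2$ with an infinite coefficient field $k$. Let $J$ be a parameter ideal and let $\mu\ge d$. Then*
$$\ell\big(R/(G_1,\dots,G_\mu)\big)\ge\beta(d,\mu)\,e(J)\,N^d-o(N^d),$$
*uniformly for $G_1,\dots,G_\mu\in J^N$.*

*Proof.* For $j\le\mu$ and $t\le\mu N$, let $\ell_j(t)$ be the least value of
$$\ell\big(R/((G_1,\dots,G_j)+J^t)\big),$$
where $J^t=R$ for $t\le0$. This length is the corank of a $k$-linear map which depends linearly on a point of $(J^N/J^{\mu N})^\mu$. As $k$ is infinite, one tuple attains all these minima at once. For this tuple, multiplication by $G_{j+1}$ gives
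$$\ell_{j+1}(t)\ge\ell_j(t)-\ell_j(t-N).\tag{9}$$

Write $J=(x_1,\dots,x_d)$ and $e=e(J)$. Then $R$ is a finite module of rank $e$ over $B=k[[x_1,\dots,x_d]]$. So there is a map $B^e\to R$ whose cokernel has dimension less than $d$. Taking the forms in (8) as the $G_i$, we obtain
$$\ell_j(t)\le e\,\psi_j(\hat t)N^d+o(N^d).\tag{10}$$

We claim that equality holds in (10). For $j=0$ this is the definition of $e$. Suppose it holds for $j$.

By lemma 1.2(3), the first lobe $\tilde L_0$ for $j+1$ is contained in the first lobe $L_0$ for $j$. Hence, for $s$ in the closure of $\tilde L_0$,
$$\psi_j(s)-\psi_j(s-1)=\psi_{j+1}(s).$$
So (9) proves the claim for $j+1$ in this range. Beyond it, $\psi_{j+1}$ is constant and $\ell_{j+1}$ is non-decreasing, so the claim holds there too.

Finally, $\ell(R/(G_1,\dots,G_\mu))\ge\ell_\mu(\mu N)$ for every tuple, which proves the proposition. ∎

### 4.2. Main theorems

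**Theorem 4.2.** *Let $R$ be a Noetherian local ring of characteristic $p$ and dimension $d\ge2$, and let $I$ be an $\mathfrak m$-primary ideal generated by $\mu$ elements. Then*
$$e_{HK}(I)\ge\beta(d,\mu)\,e(I).$$
*The constant is optimal for all $p$, $d$ and $\mu$. It remains optimal if $R$ is required to be regular, or if $I$ is required to be the maximal ideal.*

*Proof.* By section 1.1, we may assume that $R$ is a complete domain with infinite residue field. Let $J$ be a minimal reduction of $I$. It is a parameter ideal with $e(J)=e(I)$, and there is a constant $c$ such that
$$I^{[q]}\subseteq I^q\subseteq J^{q-c}$$
for all large $q$. The ideal $I^{[q]}$ is generated by $\mu$ elements. Applying proposition 4.1 with $N=q-c$, we get the inequality.

For optimality, let $k$ be infinite of characteristic $p$, and let $S=k[x_1,\dots,x_d]_{(x_1,\dots,x_d)}$. Let $I_N$ be generated by $\mu$ general forms $F_1,\dots,F_\mu$ of degree $N$. The first $d$ of them form a regular sequence, so $I_N$ contains all forms of degree $dN$, and $e(I_N)=N^d$. By (8),
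$$e_{HK}(I_N)=\ell(S/I_N)=\beta(d,\mu)N^d+o(N^d).\tag{11}$$

Now let $R_N$ be the localisation of $k[F_1,\dots,F_\mu]$ at its homogeneous maximal ideal. Then $S$ is finite over $R_N$, and the maximal ideal of $R_N$ is generated by $\mu$ elements and extends to $I_N$. By section 1.1, it has the same ratio $e_{HK}/e$ as $I_N$. ∎

**Theorem 4.3.** *Let $R$ be a Noetherian local ring of dimension $d\ge2$ which has characteristic $p$, or is regular and contains a field. If $I$ is $\mathfrak m$-primary and generated by $\mu$ elements, then*
$$e(I)\le\beta(d,\mu)^{-1}\,e(R)\,\ell(R/I).$$
*The constant is optimal in every characteristic.*

*Proof.* In characteristic $p$, combine theorem 4.2 with $e_{HK}(I)\le e(R)\ell(R/I)$.

Let $R$ be regular and contain $\mathbb Q$. Completing and truncating the generators, we may assume that $R=k[x]_{(x)}$, where $x=(x_1,\dots,x_d)$, and that $I$ is generated by polynomials $f_1,\dots,f_\mu$. Put $I'=I\cap k[x]$. There are an integer $n$ and a polynomial $u$ with $u(0)=1$ such that
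$$(x)^n\subseteq I'\subseteq(x),\qquad uI'\subseteq(f_1,\dots,f_\mu)\subseteq I'.$$

These data descend to a finitely generated subring $B\subset k$. By generic freeness, after inverting one element of $B$, all graded pieces of $\operatorname{gr}_{I'}B[x]$ are flat over $B$.

Reduce modulo a maximal ideal of $B$ and localise at $(x)$. We obtain an ideal with $\mu$ generators in a $d$-dimensional regular local ring of positive characteristic. It has the same Hilbert–Samuel function as $I$, and the inequality follows.

Optimality follows from the formula for $\ell(S/I_N)$ in (11), which holds over every infinite field. ∎

### 4.3. Open questions

The Frobenius map enters the proof in one place: it gives the generators high order without increasing their number. The resulting inequality does not mention the characteristic, which suggests the first question. Our examples only approach the constant, which suggests the second.

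**Problem 4.4.** Does the inequality of theorem 4.3 hold in every Noetherian local ring, and in particular in mixed characteristic?

**Problem 4.5.** For which $p$, $d$ and $\mu$ is there an ideal for which equality holds in theorem 4.2?
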